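\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\bd}{\partial}
\newcommand{\pcase}[1]{\medskip\noindent\textit{Case #1}}

\begin{document}

\title{Almost Convexity in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F69, 20J05}
\keywords{Almost convex, Dehn function, asymptotic cone, cohomological
dimension, Baumslag-Solitar group, distortion}

\begin{abstract}
We show that an almost convex group of cohomological dimension at most
two satisfies a polynomial isoperimetric inequality, and that all of its
asymptotic cones are simply connected. The bound previously known was
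exponential. We also show that such a group has no subgroup $BS(m,n)$
with $|m| \ne |n|$, and that its subgroups $F \times \Z$, with $F$ a
nontrivial finitely generated free group, are undistorted. It follows
that the groups $BS(m,n)$ with $|m| \ne |n|$, Higman's group,
$SL_2(\Z[1/p])$, and the snowflake groups of Brady and Bridson are not
almost convex for any finite generating set.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite generating set $A$ of a group $G$, and give the Cayley graph
$\Gamma$ the path metric $d$ in which every edge has length one. Write
$B(o,r)$ for the closed ball of radius $r$ about a vertex $o$ of this
metric graph. Following Cannon \cite{Cannon}, the pair $(G,A)$ is
\emph{almost convex} with constant $C \in \N$ if, for every integer
$r \ge 0$, any two vertices $x,y$ with $d(1,x)=d(1,y)=r$ and
$d(x,y) \le 2$ are joined by an edge path of length at most $C$ that stays
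in $B(1,r)$. We call $G$ almost convex if this holds for at least one
choice of $A$. Cannon proved that almost convex groups are finitely
presented and have solvable word problem. His method of pushing a loop
toward the identity, one sphere at a time, also gives a linear
isodiametric function and an exponential upper bound on the Dehn function.
This observation is attributed to Thurston; see \cite{GerstenSurvey}.

Each push can multiply the length of the loop by a constant, so the method
gives nothing better, and the problem arises whether the Dehn function of
an almost convex group can really grow faster than every polynomial.
To our knowledge, no such example and no better general bound has been
found. Polynomial bounds are known under stronger metric hypotheses: Elder
obtained a quadratic bound from the falsification by fellow traveler
property \cite{ElderFFTP}, and a subcubic bound from property $L_\delta$
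\cite{ElderL}. Two families with exponential Dehn function have been
excluded by arguments particular to them. Cannon, Floyd, Grayson and
Thurston \cite{CFGT} showed that cocompact lattices in Sol are not almost
convex, and Miller and Shapiro \cite{MS} proved the same for the solvable
Baumslag-Solitar groups $BS(1,n)$ with $|n|>1$.

Here we solve the problem for groups of \emph{dimension at most two}, by
which we mean that the cohomological dimension $\cd_R G$ is at most $2$
for some nonzero commutative ring $R$. This class contains the fundamental
groups of aspherical $2$-complexes and, on taking $R=\Q$, all one-relator
groups \cite{Lyndon} and all fundamental groups of graphs of virtually
free groups \cite{Bieri}. In higher dimensions the problem remains open.

Section 2 collects the facts about fillings of loops that we need. In
Section 3 we show, in Theorem \ref{thm:poly}, that an almost convex group
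of dimension at most two has simply connected asymptotic cones, and that
its Dehn function is bounded by a polynomial whose degree depends only on
$C$. The reason is that a loop can be pushed toward any vertex $o$, not
only the identity, and in dimension two the resulting fillings all pass
near a single chain that does not depend on $o$. The inequalities obtained
from the different choices of $o$ therefore hold simultaneously on this
chain. For a loop of length $L$ without a shortcut, they produce one
vertex whose distance to every point of the loop is less than $L/2$ by a
definite fraction of $L$.

In Section 4 we turn to subgroups. An almost convex group of dimension at
most two contains no Baumslag-Solitar group
$BS(m,n):=\langle a,t \mid ta^mt^{-1}=a^n\rangle$ with $0<|m|<|n|$
(Theorem \ref{thm:bs}). Moreover, each of its subgroups $F \times \Z$, with
$F$ nontrivial, finitely generated and free, is undistorted
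(Theorem \ref{thm:undist}). In particular this applies to every
subgroup $\Z^2$.

Finally, in Section 5 we deduce that a number of familiar groups have no
almost convex generating set. These include all of the groups $BS(m,n)$
with $|m| \ne |n|$, which extends the theorem of Miller and Shapiro, as
well as Higman's group, the lattices $SL_2(\Z[1/p])$, and several groups
with polynomially bounded Dehn function.

\section{Background on fillings}

Throughout this section $G$ is a finitely presented group with
$\cd_R G \le 2$, and $A$, $\Gamma$ and $d$ are as above. The graph $\Gamma$
has one edge from $g$ to $ga$ for each $g \in G$ and $a \in A$. We write
$|g|:=d(1,g)$.

Let $X$ be the Cayley complex, that is, the universal cover of the
presentation complex, of a finite presentation of $G$ whose generating set
$A'$ contains $A$. Then $\Gamma$ is a subgraph of $X$, and $G$ acts freely
on the cells of $X$ with finitely many orbits. The extra generators are
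needed only in Section 4. Distances between vertices are always measured
in the metric $d$ of $\Gamma$.

Chains are cellular, with coefficients in $R$. A \emph{loop} is a closed
edge path, and we use the same symbol for a path and for the $1$-chain that
it carries. A \emph{filling} of a loop $\gamma$ is a $2$-chain $c$ with
$\bd c=\gamma$. For a $2$-chain $c$, let $\#c$ be the number of $2$-cells
with nonzero coefficient in $c$, and let $V(c)$ be the set of vertices of
these cells.

The hypothesis on dimension enters only through the following Lemma. This
use of projectivity to control fillings is due to Gersten
\cite{GerstenDim2}; see also \cite{AMP,HMP}.

\begin{lem}[Preferred filling]\label{lem:section}
There is an $RG$-linear map $s:Z_1(X) \to C_2(X)$ such that
$\bd s(\gamma)=\gamma$ for every $1$-cycle $\gamma$. For each $m$ there is
a number $\rho(m)$ such that, whenever $\ell$ is a loop of length at most
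$m$, every vertex in $V(s(\ell))$ is within $\rho(m)$ of every vertex
of $\ell$.
\end{lem}

\begin{proof}
The sequence $0 \to Z_1(X) \to C_1(X) \to C_0(X) \to R \to 0$ is exact, and
$C_1(X)$ and $C_0(X)$ are free $RG$-modules. Since $\cd_R G \le 2$, the
module $Z_1(X)$ is projective. The map $\bd:C_2(X) \to Z_1(X)$ is onto
because $X$ is simply connected, so it has an $RG$-linear section $s$. The
last statement holds because $s$ is equivariant and there are only finitely
many $G$-orbits of loops of length at most $m$.
\end{proof}

We fix such a map $s$. The next Lemma is a standard fact of Sperner type;
we include a proof that works over $R$. Let $\mu \ge 1$ be an upper bound
for the distance between two vertices of a $2$-cell of $X$.

\begin{lem}[Deep vertex]\label{lem:deep}
Let $\gamma=\gamma_1\gamma_2\gamma_3\gamma_4$ be a loop in $\Gamma$, and
let $m \ge 0$. If $d(\gamma_1,\gamma_3)>2m+\mu$ and
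$d(\gamma_2,\gamma_4)>2m+\mu$, then for every filling $c$ of $\gamma$ there
is a vertex $z \in V(c)$ with $d(z,\gamma)>m$.
\end{lem}

\begin{proof}
Suppose not, and let $W$ be the subcomplex formed by $\gamma$ and the closed
cells that occur in $c$. Give each vertex $x$ of $W$ a color
$i(x) \in \Z/4$ with $d(x,\gamma_{i(x)}) \le m$. Two vertices at distance
at most $\mu$ cannot have colors differing by $2$. So the vertices of any
one cell of $W$ use either one color or two consecutive colors. Hence $i$
extends to a cellular map from $W$ to the cycle graph $Q$ with vertex set
$\Z/4$.

No vertex of $\gamma_j$ has color $j+2$, so for $1 \le j \le 4$ the colors
along $\gamma_j$ lift to integers in $\{j-1,j,j+1\}$. The vertex at which
$\gamma_j$ ends and $\gamma_{j+1}$ begins has color $j$ or $j+1$. Its two
lifts therefore agree for $j=1,2,3$, while the two lifts at the base point
of $\gamma$ differ by $4$. Thus the image of $\gamma$ winds once around
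$Q$, and the chain $i_*\gamma$ is nonzero. But $i_*\gamma=\bd i_*c=0$,
since $Q$ has no $2$-cells.
\end{proof}

We say that a loop $\gamma$ in $\Gamma$ \emph{divides} into loops
$\gamma_1,\dots,\gamma_N$ if the word labeling $\gamma$ is freely equal to
a product of $N$ factors, the $i$th of which is a conjugate of the word
labeling $\gamma_i$. The following criterion was proposed by Gromov
\cite[5.F]{Gromov} and developed in \cite{Papasoglu,Riley}.

\begin{propn}[Loop division]\label{propn:division}
Suppose that there are constants $N \ge 2$, $0<\theta<1$ and $L_0 \ge 1$
such that every loop in $\Gamma$ of length $L \ge L_0$ divides into at most
$N$ loops of length at most $\theta L$. Then every asymptotic cone of $G$
is simply connected, and the Dehn function of $G$ is $O(n^\alpha)$, where
$\alpha=\log N/\log(1/\theta)$.
\end{propn}

\begin{proof}
After $j$ rounds of division, a loop of length $n$ has been divided into at
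most $N^j$ loops of length at most $\max\{\theta^jn,L_0\}$. With $j$ fixed,
this is the condition shown in \cite[Theorem II.4.3.1]{BRS} to be
equivalent to simple connectivity of all asymptotic cones. Taking the least
$j$ with $\theta^j n \le L_0$ gives the bound on the Dehn function.
\end{proof}

\section{The Dehn function is polynomially bounded}

From now until the end of Section 4, the pair $(G,A)$ is almost convex with
constant $C$, and $\cd_R G \le 2$. Put $\lambda:=C+2$. By translation, the
defining property of $C$ holds for balls about every vertex. Since $G$ is
finitely presented \cite{Cannon}, the notation of Section 2 applies.

We begin with Cannon's procedure for pushing a loop inward. Hermiller and
Meier \cite{HM} characterized almost convexity by the existence of
contractions that do not move away from the base point. We need the rate
as well: the procedure moves toward the base point by a fixed proportion of
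the distance that it travels. This Lemma does not use the hypothesis on
dimension.

\begin{lem}[Descent]\label{lem:descent}
Let $o$ be a vertex and let $\gamma$ be a loop in $\Gamma$. As a
$1$-cycle, $\gamma$ is an integer combination of loops of length at most
$\lambda$ with the following property. For each vertex $z$ of one of these
loops, there is a vertex $y$ of $\gamma$ such that
$$
d(o,z)+\frac{1}{\lambda}\,d(z,y) \le d(o,y)+2 .
$$
\end{lem}

\begin{proof}
Write $h(x):=d(o,x)$. For each vertex $x \ne o$, choose an edge joining $x$
to a vertex $p(x)$ with $h(p(x))=h(x)-1$. These edges form a spanning tree
$T$ of $\Gamma$. Let $\sigma(x)$ be the path in $T$ from $o$ to $x$. For an
oriented edge $e$ from $x$ to $x'$, define
$$
\tau(e):=\sigma(x)+e-\sigma(x')
\qquad \text{and} \qquad
h(e):=\frac{h(x)+h(x')+1}{2}.
$$
The cycle $\tau(e)$ is zero when $e$ lies in $T$, and the cycle carried by
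any loop is the sum of the $\tau(e)$ over its edges. The number $h(e)$ is
the greatest distance from $o$ to a point of $e$, and it is a positive
multiple of $1/2$.

For each edge $e$ outside $T$ we construct a loop $\ell(e)$ beginning with
$e$. Orient $e$ from $x$ to $x'$ so that $h(x) \le h(x')$, and put
$r:=h(x)$. If $h(x')=r$, then $h(e)=r+1/2$, and we return from $x'$ to $x$
by a path of length at most $C$ in $B(o,r)$. If $h(x')=r+1$, then
$h(e)=r+1$. In this case we follow $T$ from $x'$ to $p(x')$, and then
return to $x$ by a path of length at most $C$ in $B(o,r)$; such a path
exists because $h(p(x'))=r$ and $d(p(x'),x) \le 2$.

In both cases $\ell(e)$ has length at most $\lambda$ and lies in
$B(o,h(e))$, and each of its edges $e'$ after the first either lies in $T$
or satisfies $h(e') \le h(e)-1/2$. We have
$\tau(e)=\ell(e)-\sum \tau(e')$, where the sum is over these later edges.
By induction on $h(e)$, the cycle $\tau(e)$ is an integer combination of
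loops $\ell(e_k)$, where $e=e_0,e_1,\dots,e_k$ runs over sequences of edges
outside $T$ such that $e_i$ lies on $\ell(e_{i-1})$ and
$h(e_i) \le h(e_{i-1})-1/2$ for $1 \le i \le k$.

Let $z$ be a vertex of such a loop $\ell(e_k)$, and let $y$ be an endpoint
of $e$. Consecutive loops $\ell(e_i)$ share a vertex and each has diameter
at most $\lambda/2$, so $d(z,y) \le (k+1)\lambda/2$. On the other hand,
$$
h(z) \le h(e_k) \le h(e)-\frac{k}{2} \le h(y)+1-\frac{k}{2}.
$$
Hence $h(z)+d(z,y)/\lambda \le h(y)+3/2$. Summing the expressions for
$\tau(e)$ over the edges $e$ of $\gamma$ completes the proof.
\end{proof}

The short loops in Lemma \ref{lem:descent} depend on $o$, but the chain
$s(\gamma)$ does not.

\begin{propn}[Maximum principle]\label{propn:max}
There is a constant $K$ with the following property. For every loop
$\gamma$ in $X$, every $z \in V(s(\gamma))$, and every vertex $o$, there is
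a vertex $y$ of $\gamma$ such that
\begin{equation}\label{eq:max}
d(o,z)+\frac{1}{\lambda}\,d(z,y) \le d(o,y)+K .
\end{equation}
\end{propn}

\begin{proof}
Note first that if \eqref{eq:max} holds and either $y$ or $z$ is moved a
distance at most $m$, then it continues to hold with $K+2m$ in place
of $K$.

Choose $m_0 \in \N$ so that each generator in $A'$ is represented by a word
over $A^{\pm 1}$ of length at most $m_0$. Replacing each edge of $\gamma$
outside $\Gamma$ by the corresponding path gives a loop $\gamma_0$ in
$\Gamma$, every vertex of which is within $m_0$ of a vertex of $\gamma$.
The cycle $\gamma-\gamma_0$ is a sum of loops of length at most $m_0+1$,
each passing through a vertex of $\gamma$.

Now apply Lemma \ref{lem:descent} to $\gamma_0$, and let
$m_1:=\max\{\lambda,m_0+1\}$. We find that $\gamma$ is an integer
combination of loops $\ell$ of length at most $m_1$, each of which has a
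vertex $z_\ell$ satisfying \eqref{eq:max}, for some vertex $y$ of $\gamma$,
with the constant $2+2m_0$. Since $s$ is linear, the given vertex $z$ lies
in $V(s(\ell))$ for one of these loops. By Lemma \ref{lem:section},
$d(z,z_\ell) \le \rho(m_1)$. So we may take $K:=2+2m_0+2\rho(m_1)$.
\end{proof}

The proof of Theorem \ref{thm:poly} has two cases. If two opposite quarters
of a long loop come close together, we cut the loop along a geodesic
between them. If they do not, we cone the loop off to a vertex lying deep
in its preferred filling.

\begin{thm}\label{thm:poly}
Let $(G,A)$ be almost convex with constant $C$, and suppose that
$\cd_R G \le 2$ for some nonzero commutative ring $R$. Then every
asymptotic cone of $G$ is simply connected, and the Dehn function of $G$ is
$O(n^\alpha)$ with
$$
\alpha=21(C+2)\ln\bigl(20(C+2)\bigr).
$$
\end{thm}

\begin{proof}
Let $N:=20\lambda$ and $\theta:=1-1/(21\lambda)$. Since
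$\ln(1/\theta) \ge 1/(21\lambda)$, by Proposition \ref{propn:division} it
suffices to show that every loop $\gamma$ in $\Gamma$ of sufficiently large
length $L$ divides into at most $N$ loops of length at most $\theta L$. The
lower bounds on $L$ required below depend only on $\lambda$, $\mu$ and $K$.

Write $\gamma=\gamma_1\gamma_2\gamma_3\gamma_4$, where each $\gamma_j$ has
length at least $L/4-1$.

\pcase{1: If $d(\gamma_1,\gamma_3) \le L/8$ or
$d(\gamma_2,\gamma_4) \le L/8$:}
Join the two subpaths in question by a geodesic of length at most $L/8$.
This divides $\gamma$ into two loops. Each consists of the geodesic and an
arc of $\gamma$ that omits one of the other two subpaths. So each has
length at most $7L/8+1$, which is at most $\theta L$ for large $L$.

\pcase{2: If $d(\gamma_1,\gamma_3)>L/8$ and $d(\gamma_2,\gamma_4)>L/8$:}
For large $L$ we have $L/9+\mu \le L/8$, so Lemma \ref{lem:deep} provides a
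vertex $z \in V(s(\gamma))$ with $d(z,\gamma)>L/18$.

Let $o$ be any vertex of $\gamma$. Every vertex $y$ of $\gamma$ satisfies
$d(o,y) \le L/2$ and $d(z,y)>L/18$. Proposition \ref{propn:max} therefore
gives
$$
d(o,z) \le \frac{L}{2}-\frac{L}{18\lambda}+K
\le \frac{L}{2}-\frac{L}{20\lambda}
$$
for large $L$. This estimate holds with the same $z$ for all $o$.

Cut $\gamma$ into $N$ consecutive subpaths of length at most $L/N+1$, and
join each cut point to $z$ by a geodesic. This divides $\gamma$ into $N$
loops, each of length at most
$$
2\Bigl(\frac{L}{2}-\frac{L}{20\lambda}\Bigr)+\frac{L}{20\lambda}+1
= L-\frac{L}{20\lambda}+1 .
$$
Again this is at most $\theta L$ for large $L$.
\end{proof}

\section{Restrictions on subgroups}

Let $H$ be a subgroup of $G$ with a finite presentation whose Cayley
complex $Y$ is contractible. Take $A'$ to be the disjoint union of $A$ and
the generating set of this presentation. Then the $1$-skeleton $Y^{(1)}$ is
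a subgraph of $X^{(1)}$, and $\bd:C_2(Y) \to Z_1(Y)$ is an isomorphism. We
use the notation $\#c$ and $V(c)$ for $2$-chains of $Y$ as well.

The following Lemma is a version of the retraction in Gersten's subgroup
theorem \cite{GerstenDim2}, in which we also keep track of where the cells
lie.

\begin{lem}[Retraction]\label{lem:retract}
There are an $RH$-linear map $\Phi:Z_1(X) \to C_2(Y)$ and a constant $M$
such that:
\begin{enumerate}
\item $\Phi(\bd c)=c$ for every $c \in C_2(Y)$.
\item For every $\gamma \in Z_1(X)$, we have
$\#\Phi(\gamma) \le M \cdot \#s(\gamma)$, and each vertex in
$V(\Phi(\gamma))$ is within $M$ of a vertex in $V(s(\gamma))$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $H$ acts freely on the vertices and edges of $X$, and $Y^{(1)}$
is connected. Working one orbit at a time, we can therefore define an
$H$-equivariant retraction $\pi:X^{(1)} \to Y^{(1)}$ that sends vertices to
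vertices and edges to edge paths.

Let $\mathcal S$ be the set of $2$-cells of $X$ that occur in $s(\bd c)$
for some $2$-cell $c$ of $Y$. This set is a finite union of $H$-orbits.
Define an $RH$-linear map $\psi:C_2(X) \to C_2(Y)$ by setting
$\psi(f):=\bd^{-1}\pi_*\bd f$ for $f \in \mathcal S$, and $\psi(f):=0$ for
every other $2$-cell $f$. Let $\Phi:=\psi \circ s$.

For $c \in C_2(Y)$, only cells of $\mathcal S$ occur in $s(\bd c)$, so
$$
\Phi(\bd c)=\bd^{-1}\pi_*\bd s(\bd c)=\bd^{-1}\pi_*\bd c=c .
$$
Since $\mathcal S$ has finitely many $H$-orbits, there is an $M$ such that,
for every $2$-cell $f$ of $X$, we have $\#\psi(f) \le M$ and $V(\psi(f))$
lies within $M$ of $V(f)$. This gives (2).
\end{proof}

Baumslag-Solitar subgroups are now excluded by the usual count of the cells
in a $t$-corridor.

\begin{thm}\label{thm:bs}
An almost convex group of dimension at most two has no subgroup isomorphic
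to $BS(m,n)$, where $m$ and $n$ are nonzero and $|m| \ne |n|$.
\end{thm}

\begin{proof}
Suppose that $H=\langle a,t \mid ta^mt^{-1}a^{-n}\rangle$ is such a
subgroup. We may assume that $|m|<|n|$. The presentation complex is a graph
of circles with $\pi_1$-injective attaching maps, so $Y$ is contractible.

Define a word $u_k$ representing $a^k$ recursively. If $|k|<|n|$, let
$u_k:=a^k$. Otherwise write $k=j+nq$ with $|j|<|n|$ and $|nq| \le |k|$, and
let $u_k:=a^jtu_{mq}t^{-1}$. Since $|mq| \le |m/n|\,|k|$, the length of
$u_k$ is $O(\log(|k|+2))$. Every prefix of $u_k$ has nonnegative
$t$-exponent sum.

For $q \ge 2$, the word $v:=tu_{mq}t^{-1}$ represents $a^{nq}$. So
$vav^{-1}a^{-1}$ labels a loop $\gamma_q$ in $Y$, based at $1$, of length
$O(\log q)$. For $j \in \Z$, let $e_j$ be the $t$-edge starting at
$a^{nj}$. The only $t$-edges of $\gamma_q$ that start in
$\langle a\rangle$ are those starting at $1$, $a^{nq}$, $a^{nq+1}$ and $a$.
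As $|n| \ge 2$, the coefficient of $e_j$ in $\gamma_q$ is $1$ for $j=0$, is
$-1$ for $j=q$, and is zero otherwise.

Let $c_j$ be the $2$-cell of $Y$ based at $a^{nj}$. The edge $e_j$ has
coefficient $1$ in $\bd c_j$ and coefficient $-1$ in $\bd c_{j-1}$, and it
lies on no other $2$-cell of $Y$. By Lemma \ref{lem:retract}(1),
$\Phi(\gamma_q)$ is the filling of $\gamma_q$ in $Y$. If $x_j$ is the
coefficient of $c_j$ in this filling, then $x_j-x_{j-1}$ is the coefficient
of $e_j$ in $\gamma_q$. Only finitely many $x_j$ are nonzero, so
$x_0=\dots=x_{q-1}=1$. Hence
$$
q \le \#\Phi(\gamma_q) \le M \cdot \#s(\gamma_q).
$$

On the other hand, a polynomial bound on the Dehn function does not depend
on the finite presentation. So by Theorem \ref{thm:poly}, the cycle
$\gamma_q$ is a sum of $O((\log q)^\alpha)$ terms $\pm\bd f$, with $f$ a
$2$-cell of $X$. The numbers $\#s(\bd f)$ are bounded, and so
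$\#s(\gamma_q)=O((\log q)^\alpha)$. For large $q$ this is a contradiction.
\end{proof}

Recall that a finitely generated subgroup $H$ of $G$ is \emph{undistorted}
if word length in $H$ is bounded above by a linear function of word length
in $G$. To prove the next theorem we apply Proposition \ref{propn:max} to
the loop formed by a geodesic and a translate of it. We have no control
over where the geodesic goes, but the contributions of the two copies
cancel when coefficients are summed along the direction of translation.

\begin{thm}\label{thm:undist}
Let $G$ be an almost convex group of dimension at most two, and let $F$ be
a nontrivial finitely generated free group. Then every subgroup of $G$
isomorphic to $F \times \Z$ is undistorted.
\end{thm}

\begin{proof}
Write the subgroup as $H=F \times \langle b\rangle$. For the standard
presentation of $H$, the complex $Y$ is the product of the Cayley tree
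$T_F$ of $F$ with a line. Let $\|f\|$ denote word length in $F$, and define
$$
\nu(f):=\min\{\,|fb^k| : k \in \Z\,\}.
$$
For an edge $\epsilon$ of $T_F$ and $c \in C_2(Y)$, let
$\kappa_\epsilon(c)$ be the sum of the coefficients in $c$ of the squares
lying over $\epsilon$. These squares form a single
$\langle b\rangle$-orbit, so $\kappa_\epsilon(bc)=\kappa_\epsilon(c)$.

We first show that there is a constant $K_1$ such that
\begin{equation}\label{eq:nu}
\nu(f')+\frac{1}{\lambda}\,\nu(f'^{-1}f) \le \nu(f)+K_1
\end{equation}
whenever $f \ne 1$ and $f'$ is a vertex of the segment $[1,f]$ in $T_F$.

Choose $g=fb^k$ with $|g|=\nu(f)$. Let $\sigma$ be a geodesic in $\Gamma$
from $1$ to $g$, and let $e$ be the $b$-edge of $Y$ from $1$ to $b$. Since
$b$ commutes with $g$, there is a loop
$$
\gamma:=\sigma+ge-b\sigma-e
$$
in $X$. Let $w$ be the path in $Y$ from $1$ to $g$ labeled by the reduced
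word for $f$ followed by $b^k$. Then $\sigma-w$ is a $1$-cycle of $X$, and
$$
\gamma=(1-b)(\sigma-w)+(w+ge-bw-e).
$$
The last term is the boundary of a chain $c$ consisting of one square, with
coefficient $\pm 1$, over each edge of $[1,f]$. Lemma \ref{lem:retract}
gives $\Phi(\gamma)=(1-b)\Phi(\sigma-w)+c$, and hence
$\kappa_\epsilon(\Phi(\gamma))=\pm 1$ for each edge $\epsilon$ of $[1,f]$.
In particular, some square over an edge containing $f'$ occurs in
$\Phi(\gamma)$. So $V(\Phi(\gamma))$ contains a vertex of the form
$z=f'b^l$.

By Lemma \ref{lem:retract}(2), and Proposition \ref{propn:max} with $o=1$,
there is a vertex $y$ of $\gamma$ such that
$$
|z|+\frac{1}{\lambda}\,d(z,y) \le |y|+K+2M .
$$
The vertex $y$ lies on $\sigma$ or on $b\sigma$, and the endpoints $b$ and
$gb$ of $b\sigma$ are at distance $|b|$ from $1$ and $g$, respectively.
Therefore $|y|+d(y,g) \le |g|+2|b|$, and so
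$$
|z|+\frac{1}{\lambda}\,d(z,g) \le |y|+d(y,g)+K+2M \le |g|+K_1,
$$
where $K_1:=2|b|+K+2M$. Since $|z| \ge \nu(f')$ and
$d(z,g)=|f'^{-1}fb^{k-l}| \ge \nu(f'^{-1}f)$, this proves \eqref{eq:nu}.

Balls in $G$ are finite, so only finitely many $f \in F$ satisfy
$\nu(f) \le \lambda(K_1+1)$. Choose an integer $p$ larger than $\|f\|$ for
all of them. If $\|f\| \ge p$ and $f'$ is the vertex of $[1,f]$ with
$\|f'\|=\|f\|-p$, then \eqref{eq:nu} gives $\nu(f) \ge \nu(f')+1$. By
induction $\nu(f) \ge \lfloor \|f\|/p \rfloor$, and consequently
\begin{equation}\label{eq:lin}
\|f\| \le p\,(|fb^k|+1) \qquad \text{for all } f \in F,\ k \in \Z .
\end{equation}

It remains to bound $|k|$. Choose $1 \ne a \in F$. The argument above also
applies to the subgroup $\langle b\rangle \times \langle a\rangle$, with
$\langle b\rangle$ as the free factor and $a$ in the role of $b$. It yields
a constant $p'$ with $|k| \le p'(|b^k|+1)$ for all $k$. Now
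$|b^k| \le |fb^k|+|f|$, and $|f|$ is at most a constant multiple of
$\|f\|$. Together with \eqref{eq:lin}, this bounds $\|f\|+|k|$ by a linear
function of $|fb^k|$.
\end{proof}

\section{Groups with no almost convex generating set}

We use the standard fact that the fundamental group of a graph of groups
has $\cd_R \le 2$ if its vertex groups have $\cd_R \le 2$ and its edge
groups have $\cd_R \le 1$. We also use that virtually free groups have
$\cd_\Q \le 1$. See \cite{Bieri} for both.

\begin{cor}\label{cor:examples}
None of the following groups is almost convex with respect to any finite
generating set.
\begin{enumerate}
\item The group $BS(m,n)$ with $m,n \ne 0$ and $|m| \ne |n|$, and every
finitely generated one-relator group that contains it.
\item Higman's group
$\langle a_i \ (i \in \Z/4) \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\rangle$.
\item The group $SL_2(\Z[1/p])$, for $p$ prime.
\item The snowflake groups of Brady and Bridson \cite{BB},
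$$
G_{p,q}:=\langle a,b,u,v \mid [a,b]=1,\ ua^qu^{-1}=a^pb,\
va^qv^{-1}=a^pb^{-1}\rangle,
$$
for integers $p>q \ge 1$.
\item The HNN extension
$\langle P,t \mid tft^{-1}=f \text{ for all } f \in F\rangle$, where $P$ is
a finitely generated group of dimension at most two and $F$ is a distorted
finitely generated free subgroup of $P$.
\end{enumerate}
\end{cor}

\begin{proof}
The first three statements follow from Theorem \ref{thm:bs}. One-relator
groups have $\cd_\Q \le 2$ by \cite{Lyndon}. Higman's group contains
$BS(1,2)$ \cite{Higman}, and its presentation complex is aspherical
\cite{DV}. The group $SL_2(\Z[1/p])$ is an amalgam of two copies of the
virtually free group $SL_2(\Z)$ \cite[II.1.4]{Serre}, and the matrices
$$
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\qquad \text{and} \qquad
\begin{pmatrix}p&0\\0&p^{-1}\end{pmatrix}
$$
generate a copy of $BS(1,p^2)$.

The other two statements follow from Theorem \ref{thm:undist}. The group
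$G_{p,q}$ is a double HNN extension of $\langle a,b\rangle \cong \Z^2$ over
cyclic subgroups, so it has dimension at most two. The identity
$a^{2pk}=(ua^{qk}u^{-1})(va^{qk}v^{-1})$ shows that the limit
$\eta:=\lim_{k \to \infty}|a^k|/k$ satisfies $2p\eta \le 2q\eta$. So
$\eta=0$, and $\langle a,b\rangle$ is distorted. The group in (5) also has
dimension at most two, and it contains $F \times \langle t\rangle$ by
Britton's Lemma. This subgroup is distorted, because $F$ is undistorted in
$F \times \langle t\rangle$ but is already distorted in $P$.
\end{proof}

The groups $G_{p,q}$ have polynomially bounded Dehn functions \cite{BB},
and Cashen, Hoda and Woodhouse \cite{CHW} showed that all asymptotic cones
of $G_{p,1}$ are simply connected for $p \ge 3$. So the converse of
Theorem \ref{thm:poly} is false. Olshanskii and Sapir \cite{OS} constructed
a multiple HNN extension of a free group with cubic Dehn function, linear
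isodiametric function, and no simply connected asymptotic cone. By
Theorem \ref{thm:poly}, this group is not almost convex either.

Almost convexity cannot be weakened to minimal almost convexity in
Theorems \ref{thm:poly} and \ref{thm:bs}, since Elder and Hermiller
\cite{EH} proved that $BS(1,2)$ has the weaker property, in which the
constant $C$ is replaced by $2r-1$ for large $r$. The hypothesis on
dimension cannot be removed from Theorem \ref{thm:undist}: the integral
Heisenberg group is almost convex \cite{Shapiro}, has dimension three, and
contains a distorted $\Z^2$. We do not know whether it can be removed from
Theorem \ref{thm:poly}, nor whether the exponent in that theorem can always
be taken to be $2$.

\end{document}
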